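# Real Elements of Dual Canonical Bases and Their Newton Polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A dual canonical basis element is real if its square is again a basis element, up to a power of $q$. For every symmetrizable Kac–Moody algebra, we characterize the real elements without reference to the basis. They are the elements $x$ of a quantum unipotent cell such that the origin is a vertex of the Newton polytope of the product of $x$ with its twist. Consequently, a real element is determined by its Newton polytope, and its divisors are real. It is also the character of a simple module over every quiver Hecke algebra of the given type, over any field. Leclerc's conjecture follows in all symmetrizable types.

## 1 Introduction

### 1.1 Background

**Real elements.** Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra, and let $\mathrm B^{\rm up}$ be the dual canonical basis of $\mathrm U=\mathrm U_q^-(\mathfrak g)$. An element $b\in \mathrm B^{\rm up}$ is *real* if $b^2\in q^{\mathbb Z}\mathrm B^{\rm up}$. Quantum cluster monomials are real [KKKO2, Q2], and the converse is the multiplicative reachability conjecture [Q1]. See [Sak] for recent progress in the acyclic case.

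Cluster monomials are defined without any basis, whereas the definition of reality depends on $\mathrm B^{\rm up}$. Other natural bases give different elements in general. The simple modules over a quiver Hecke algebra form a basis that depends on the characteristic [Wil] and on the parameters [Kas2]. For non-symmetric $\mathfrak g$, it generally differs from $\mathrm B^{\rm up}$, whose structure constants can be negative. So one should ask whether reality is intrinsic.

**Leclerc's conjecture.** Real elements are also expected to multiply in a controlled way.

**Conjecture 1.1** ([Lec, Conjecture 1]). *Let $b_1,b_2\in\mathrm B^{\rm up}$, with $b_1$ real and $b_1b_2\notin q^{\mathbb Z}\mathrm B^{\rm up}$. Then*
$$b_1b_2=q^hb'+q^sb''+\sum_{c\ne b',b''}\gamma_c\,c,$$
*where $b'\neq b''$, $h<s$, and $\gamma_c\in q^{h+1}\mathbb Z[q]\cap q^{s-1}\mathbb Z[q^{-1}]$.*

Kang, Kashiwara, Kim and Oh proved this for symmetric $\mathfrak g$, using R-matrices [KKKO2]. Qin proved it in symmetrizable type when $b_1$ is a cluster monomial and $b_2$ lies in the same quantum unipotent subgroup. He also proposed an analog for common triangular bases [Q1].

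Folding does not directly reduce the conjecture to the symmetric case. The structure constants become traces of a diagram automorphism, and these traces may vanish. A real element therefore need not obviously lift to a real module.

### 1.2 Main results

Let $\mathcal A$ be the quantum unipotent cell of a Weyl group element $w$. Let $\mathbf L$ be its rescaled dual canonical basis, and let $\eta$ be its twist automorphism. A reduced word of $w$ embeds $\mathcal A$ into a quantum torus. Write $P(x)$ for the Newton polytope of $x$ in that torus.

**Theorem 1.2** (Theorem 5.2). *For $0\ne x\in\mathcal A$, the following are equivalent.*

1. *$x$ is a scalar multiple of a real element of $\mathbf L$.*
2. *For some $n\geq 2$, both $x$ and $x^n$ are scalar multiples of elements of $\mathbf L$.*
3. *The origin is a vertex of $P(\eta(x)x)$.*
4. *For every $n\ge1$, each $z\in\mathcal A$ with $P(z)\subset nP(x)$ is a scalar multiple of $x^n$.*
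5. *Each $z\in\mathcal A$ with $P(z)\subset 2P(x)$ is a scalar multiple of $x^2$.*

Conditions (3)–(5) do not mention the basis. They apply to all of $\mathrm U$, because each weight space embeds in $\mathcal A$ for large $w$.

**Theorem 1.3** (Theorem 5.3). *Let $b\in\mathrm B^{\rm up}$ be real.*

1. *For every quiver Hecke algebra of type $\mathfrak g$, over any field and with any parameters, $b$ is the class of a simple module all of whose convolution powers are simple.*
2. *If $b=xy$ in $\mathrm U$, then $x$ and $y$ are scalar multiples of real elements of $\mathrm B^{\rm up}$.*

For cluster monomials and symmetric quiver Hecke algebras, (1) goes back to [KKKO2]. Part (2) parallels the irreducibility of cluster variables [GLS].

**Theorem 1.4** (Theorem 5.5). *Conjecture 1.1 holds for every symmetrizable $\mathfrak g$. Qin's analog holds for all quantum unipotent cells.*

The proof has three ingredients.

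- *Vertices.* Each vertex of the Newton polytope of a basis element has coefficient $1$ and determines the element, once a generic direction selecting that vertex is fixed (Theorem 3.3). Vertex terms therefore cannot cancel under folding. For the lexicographic order this is the string parametrization, see [Kav]. The analog for theta functions is the valuative independence of [CMMM]. Our argument is in the spirit of the cuspidal decompositions of [TW].
- *A bilinear form.* We construct a form for which $b^2$ and $\eta(b)b$ have the same norm (Proposition 4.1). It is modelled on the Schur pairing of [GT, AG]. A related crystal lattice is constructed in [FL].
- *Convexity.* An integration by parts produces a vertex of $P(\eta(b)b)$ whose coefficient is a non-positive power of $q$ (Lemma 3.6).

We do not prove the reachability conjecture, nor Qin's analog for an arbitrary injective-reachable seed. We also leave open the converse of Theorem 1.3(1).

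### 1.3 Contents

Section 2 collects the known results we use. Section 3 studies Newton polytopes. Section 4 constructs the bilinear form and shows that reality forces the vertex condition. Section 5 proves the main results.

## 2 Basics of dual canonical bases

### 2.1 Bases and minors

We follow [Lus], with $q=v^{-1}$. The algebra $\mathrm U$ has generators $f_i$, $i\in I$, of weight $|f_i|=\alpha_i$, where $(\alpha_i,\alpha_i)\in2\mathbb Z_{>0}$. Give $\mathrm U\otimes \mathrm U$ the product
$$(x_1\otimes x_2)(y_1\otimes y_2)=q^{-(|x_2|,|y_1|)}x_1y_1\otimes x_2y_2 .$$
Let $r\colon \mathrm U\to \mathrm U\otimes \mathrm U$ be the homomorphism with $r(f_i)=f_i\otimes1+1\otimes f_i$. The symmetric form on $\mathrm U$ satisfies $(f_i,f_j)=\delta_{ij}/(1-q^{(\alpha_i,\alpha_i)})$ and $(xy,z)=(x\otimes y,r(z))$.

The basis $\mathrm B^{\rm up}\subset \mathrm U$ is dual to the canonical basis $\{b^{\rm low}\}$. Both are *almost orthonormal*: their Gram matrices are the identity modulo $q\mathbb Z[[q]]$. If $b_1b_2=\sum c_b(q)\,b$, then $c_b\in\mathbb Z[q^{\pm1}]$ and
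$$b_2b_1=q^{-(|b_1|,|b_2|)}\sum c_b(q^{-1})\,b.\tag{2.1}$$

For dominant $\lambda$, let $V(\lambda)$ be the simple module with highest weight vector $v_\lambda$. Give it the form with $(v_\lambda,v_\lambda)=1$ and $(f_iu,u')=(u,e_iu')$. Define $D_{u,u'}\in \mathrm U$ by $(D_{u,u'},x)=(u,xu')$. The upper global basis of $V(\lambda)$ consists of the vectors $u_b$ with $D_{u_b,v_\lambda}=b$, where $b^{\rm low}v_\lambda\neq0$.

Fix $\rho$ with $\rho(h_i)=1$ for all $i$, and put $d_n(\beta)=n(\rho,\beta)-(\beta,\beta)/2$. We write $o(1)$ for a quantity that stays in a fixed finite-dimensional space and tends to $0$ $q$-adically as $n\to\infty$.

**Lemma 2.1.** *For $\lambda=n\rho$ and $x$ of weight $\beta$, we have $D_{xv_\lambda,v_\lambda}=q^{-d_n(\beta)}(x+o(1))$.*

*Proof.* We must show $(xv_\lambda,yv_\lambda)=q^{-d_n(\beta)}((x,y)+o(1))$. Let $y=f_{j_1}\cdots f_{j_m}$. In $e_iyv_\lambda$, the term omitting $f_{j_k}=f_i$ has coefficient
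$$\Big[\big\langle h_i,\lambda-\textstyle\sum_{l>k}\alpha_{j_l}\big\rangle\Big]_i=q^{d_n(\beta-\alpha_i)-d_n(\beta)}\,\frac{q^{-(\alpha_i,\sum_{l<k}\alpha_{j_l})}}{1-q^{(\alpha_i,\alpha_i)}}\,(1+o(1)).$$
The fraction is the corresponding coefficient for the adjoint of left multiplication by $f_i$ on $\mathrm U$. Induct on $m$. ∎

### 2.2 Quantum unipotent cells

Fix a reduced word $(i_1,\dots,i_\ell)$ of $w$. For $a\in\mathbb N^\ell$, put $f^{(a)}=f_{i_1}^{(a_1)}\cdots f_{i_\ell}^{(a_\ell)}$. Let $J_w$ be the orthogonal complement of the span of the $f^{(a)}$. It is an ideal spanned by a subset of $\mathrm B^{\rm up}$. For suitable $w$, it vanishes in any prescribed finite set of weights [Kas1].

Let $v_{w\lambda}$ be the extremal global basis vector, and put $D_\lambda=D_{v_{w\lambda},v_\lambda}$. Let $A(w)=\mathrm A_q[N_-(w)]$ be the quantum unipotent subgroup.

**Theorem 2.2** ([Kim]; [KO, Sections 3–6], in particular Theorems 4.13 and 6.1).

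1. *The algebra $A(w)$ is spanned by the $D_{v_{w\lambda},u}$, and has the basis $\mathrm B(w)=\mathrm B^{\rm up}\cap A(w)$. Each $D_{v_{w\lambda},u_b}$ lies in $\mathrm B(w)\cup\{0\}$.*
2. *For $b\in \mathrm B(w)$, we have $q^{(\lambda,|b|)}D_\lambda b\in \mathrm B(w)$ and $D_\lambda b=q^{-(\lambda+w\lambda,|b|)}bD_\lambda$. Moreover, $D_\lambda D_\mu\in q^{\mathbb Z}D_{\lambda+\mu}$.*
3. *The map $A(w)\to \mathrm U/J_w$ becomes an isomorphism after inverting the $D_\lambda$. The localized algebra $\mathcal A$ has a basis consisting of the elements $z$ with $q^{(\lambda,|z|)}D_\lambda z\in \mathrm B(w)$ for all large $\lambda$. This basis contains the image of $\mathrm B^{\rm up}\setminus J_w$.*
4. *There is an automorphism $\eta$ of $\mathcal A$ that permutes this basis, negates weights, and satisfies*
$$\eta(D_{u,v_\lambda})=q^{(\lambda,\beta)}D_\lambda^{-1}D_{v_{w\lambda},u}\qquad(u\in V(\lambda)_{\lambda-\beta}).$$

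Extend scalars to $\mathbb Q(q^{1/2})$, and multiply each basis element of weight $\beta$ by $q^{-(\beta,\beta)/4}$. Call the resulting basis $\mathbf L$. It is permuted by $\eta$. By (2.1), reversing a product of two elements of $\mathbf L$ replaces $q$ by $q^{-1}$ in its expansion. Moreover, $\mathbf L$ is the common triangular basis [Q2, Theorem 9.5.1].

Let $\Delta\in\mathbf L$ be the rescaled $D_\rho$, so that $\eta(\Delta)=\Delta^{-1}$. For homogeneous $x$, write $\Delta x=q^{2\kappa}x\Delta$ and put $Tx=q^{-\kappa}\Delta x$. The operator $T$ permutes $\mathbf L$. A large power of $T$ moves any given element of $\mathbf L$ into the rescaled $\mathrm B(w)$.

### 2.3 Quiver Hecke algebras and folding

Let $R$ be a quiver Hecke algebra [KL]. Its part $R_n$ on $n$ strands has a basis $\tau_\pi x^{\mathbf k}e(\nu)$, where $\pi\in\mathfrak S_n$ and $\nu$ is a word of length $n$. Changing the reduced expression of $\pi$ changes $\tau_\pi$ by terms with shorter permutations.

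Modules are graded and finite-dimensional. The classes of the self-dual simple modules form a basis of $\mathrm U$, with $([M],f_{\nu_1}\cdots f_{\nu_n})=\dim_qe(\nu)M$. Convolution $\circ$ and restriction induce the product and $r$. We suppress grading shifts in homomorphisms.

**Lemma 2.3** ([KKKO1, Section 3]). *Let $M$ be simple, $X\subset M\circ N$ a nonzero submodule, and $K\circ M\to C$ a nonzero homomorphism. Then the composite $K\circ X\to K\circ M\circ N\to C\circ N$ is nonzero. The same holds with all products reversed.*

The Cartan datum of $\mathfrak g$ comes from a symmetric one with an admissible automorphism $\sigma$ [Lus, 14.1.2]. Each $i\in I$ is a $\sigma$-orbit of pairwise non-adjacent vertices, and $\alpha_i=\sum_{j\in i}\tilde\alpha_j$. Tildes refer to the symmetric datum.

Let $\tilde R$ be its quiver Hecke algebra over $\mathbb C$ with the geometric parameters. By [VV, Rou], its self-dual simple modules give $\tilde{\mathrm B}^{\rm up}$. Moreover, $\tilde R$ is Morita equivalent to a non-negatively graded algebra that is semisimple in degree zero. Hence the following holds for modules over $\tilde R$ and over $\tilde R\otimes\tilde R$.

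**(P)** *Write the composition factors as $q^mL$ with $L$ self-dual. All those with the largest $m$ occur in the socle.*

The next statement is Lusztig's construction of the canonical basis by traces of $\sigma$, in dual form.

**Theorem 2.4** ([Lus, Chapters 12–14], [VV, Rou]; see also [McN]). *There is a weight-preserving bijection $b\mapsto L_b$ from $\mathrm B^{\rm up}$ to the self-dual simple $\tilde R$-modules fixed by $\sigma$, with the following properties.*

1. *The coefficient of $q^mb$ in $b_1b_2$ is a sum of $[L_{b_1}\circ L_{b_2}:q^mL_b]$ roots of unity.*
2. *The coefficient of $q^mb_1\otimes\dots\otimes b_k$ in the iterated coproduct of $b$ is a sum of $[\operatorname{Res}L_b:q^mL_{b_1}\boxtimes\dots\boxtimes L_{b_k}]$ roots of unity.*

In particular, such a coefficient is $0$ when the multiplicity is $0$, and $\pm1$ when the multiplicity is $1$.

## 3 Newton polytopes

### 3.1 The Feigin homomorphism

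Define a skew form on $\mathbb R^\ell$ by
$$\omega(a,a')=\tfrac12\sum_{j<k}(\alpha_{i_j},\alpha_{i_k})(a_ja'_k-a'_ja_k).$$
Consider the quantum torus with $X^aX^{a'}=q^{\omega(a,a')}X^{a+a'}$. The Feigin homomorphism sends $x\in \mathrm U$ of weight $\beta$ to
$$\Psi(x)=q^{(\beta,\beta)/4}\sum_{a}(x,f^{(a)})X^a .$$
Its kernel is $J_w$. We use two facts from the quantum Chamber Ansatz [Oya].

- Each $\Psi(D_\lambda)$ is a monomial, so $\Psi$ extends to an embedding of $\mathcal A$.
- There are $y_1,\dots,y_\ell\in\mathbf L$ whose images are monomials with exponents forming a basis of $\mathbb Z^\ell$. They are the images under $\eta^{-1}$ of the rescaled flag minors.

Let $P(x)$ be the convex hull of the exponents of $\Psi(x)$. Call a linear form $\xi$ on $\mathbb R^\ell$ *generic* if it is injective on $\mathbb Q^\ell$. For generic $\xi$, put $h_\xi(x)=\max\xi(P(x))$. The maximum is attained at a single vertex $a_\xi(x)$, the *leading exponent*. We have $h_\xi(xy)=h_\xi(x)+h_\xi(y)$.

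The *leading coefficient* is the coefficient of $X^{a_\xi(x)}$. For basis elements of $\mathrm U$, we always compute it after rescaling, so it equals $(x,f^{(a_\xi(x))})$.

A family is *adapted* if, for each generic $\xi$, its members outside $J_w$ have distinct leading exponents. In that case $h_\xi$ of a linear combination is the maximum of $h_\xi$ over the members that occur.

### 3.2 Vertices of simple modules

Let $R$ be any quiver Hecke algebra, and let $O_1,\dots,O_\ell$ be sets of vertices. For $\mathbf n\in\mathbb N^\ell$ with sum $n$, let $e(\mathbf n)$ be the sum of the $e(\nu)$ over $\nu\in O_1^{n_1}\times\dots\times O_\ell^{n_\ell}$. Let $R_{\mathbf n}\subset e(\mathbf n)R_ne(\mathbf n)$ be the parabolic subalgebra, in which each strand stays in its block.

**Lemma 3.1.** *Let $M$ be an $R_n$-module, and let $\mathbf n$ be a vertex of $\operatorname{conv}\{\mathbf n':e(\mathbf n')M\ne0\}$. Then every $R_{\mathbf n}$-submodule $N$ of $e(\mathbf n)M$ is stable under $e(\mathbf n)R_ne(\mathbf n)$.*

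*Proof.* We show $e(\mathbf n)\tau_\pi e(\nu)N\subset N$ by induction on the length of $\pi$. By the induction hypothesis, we may choose any reduced expression. We may assume that $\pi$ does not preserve the blocks and that $e(\mathbf n)\tau_\pi e(\nu)\neq0$.

Let $k(p)$ be the block containing the position $p$. Put
$$k^+(p)=\max\big(k(p),k(\pi p)\big),\qquad k^-(p)=\min\big(k(p),k(\pi p)\big).$$
Let $\mathbf n^\pm$ record the sizes of the fibers of $k^\pm$. Then $\mathbf n^++\mathbf n^-=2\mathbf n$. Some strand moves to a later block, so $\sum_kk\,n_k^+>\sum_kk\,n_k$, and hence $\mathbf n^\pm\neq\mathbf n$. Since $\mathbf n$ is a vertex, $e(\mathbf n^\epsilon)M=0$ for some sign $\epsilon$.

Let $\pi_1$ be the permutation sorting the positions by $k^\epsilon$ and keeping the original order within each fiber. If $p<p'$ and $k^\epsilon(p)>k^\epsilon(p')$, then $k(\pi p)>k(\pi p')$. So every inversion of $\pi_1$ is an inversion of $\pi$, and we may take $\tau_\pi=\tau_{\pi\pi_1^{-1}}\tau_{\pi_1}$.

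Now $\nu_p\in O_{k(p)}\cap O_{k(\pi p)}\subset O_{k^\epsilon(p)}$. Therefore $\tau_{\pi_1}e(\nu)M\subset e(\mathbf n^\epsilon)M=0$. ∎

We apply this in two settings:

- (a) $R$ is of type $\mathfrak g$, and $O_k=\{i_k\}$;
- (b) $R=\tilde R$, and $O_k$ is the orbit $i_k$.

In both, a weight $\beta\in\mathbb NO_k$ carries a unique self-dual simple module $L(\beta)$. Its dimension is $\operatorname{ht}(\beta)!$. For generic $\xi$, define
$$h_\xi(M)=\max\big\{\xi(n_1/|O_1|,\dots,n_\ell/|O_\ell|):e(\mathbf n)M\neq0\big\},$$
with $\max\varnothing=-\infty$. This is the maximum of $h_\xi$ over the composition factors. It is additive under convolution, by the shuffle formula.

**Lemma 3.2.** *Let $M,M'$ be self-dual simple modules whose values of $h_\xi$ are finite and attained at $\mathbf n,\mathbf n'$.*

1. *$e(\mathbf n)M\cong L(\beta_1)\boxtimes\dots\boxtimes L(\beta_\ell)$ for some $\beta_k\in\mathbb NO_k$.*
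2. *If $\mathbf n=\mathbf n'$ and $e(\mathbf n)M\cong e(\mathbf n)M'$ as $R_{\mathbf n}$-modules, then $M\cong M'$.*
3. *Counted with multiplicity, exactly one composition factor $X$ of $M\circ M'$ has $h_\xi(X)=h_\xi(M)+h_\xi(M')$.*

*Proof.* (1) The $e(\mathbf n)R_ne(\mathbf n)$-module $e(\mathbf n)M$ is simple. By Lemma 3.1, it is simple over $R_{\mathbf n}$. It is also self-dual.

(2) Apply Lemma 3.1 to the graph of the isomorphism inside $e(\mathbf n)(M\oplus M')$. The isomorphism is then $e(\mathbf n)R_ne(\mathbf n)$-linear, and this implies $M\cong M'$.

(3) By the shuffle formula, $e(\mathbf n+\mathbf n')(M\circ M')$ has block weights $\beta_k+\beta'_k$ and dimension $\prod_k(n_k+n_k')!$. It is therefore simple over $R_{\mathbf n+\mathbf n'}$. ∎

### 3.3 Adapted bases

**Theorem 3.3.** *Let $R$ be any quiver Hecke algebra of type $\mathfrak g$.*

1. *The basis $\mathrm B^{\rm up}$ and the basis of self-dual simple $R$-modules are adapted. All their leading coefficients equal $1$.*
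2. *There is a weight-preserving bijection $b\mapsto S_b$ between their members outside $J_w$, with $P(b)=P([S_b])$.*
3. *$h_\xi(L_b)=h_\xi(b)$ for all $b\in \mathrm B^{\rm up}$.*

*Proof.* For $R$, part (1) is Lemma 3.2(1),(2) in setting (a).

Now use setting (b), with $M=L_b$ and $h_\xi(M)$ finite. Since $M$ is $\sigma$-fixed, the weights $\beta_k$ in Lemma 3.2(1) are $\sigma$-fixed. Thus $\beta_k=a_k\alpha_{i_k}$ for some $a\in\mathbb N^\ell$. By Theorem 2.4(2), we get $(b,f^{(a)})=\pm1$, and $(b,f^{(a')})=0$ whenever $\xi(a')>\xi(a)$. If $h_\xi(M)=-\infty$, the same theorem gives $\Psi(b)=0$. This proves (3). Lemma 3.2(2) then shows that $\mathrm B^{\rm up}$ is adapted.

It remains to prove (2) and to determine the signs. Fix a weight $\beta$. The members of either family outside $J_w$ give a basis of $\Psi(\mathrm U_\beta)$. So for each generic $\xi$, both families have the same set of leading exponents, namely those of the nonzero elements of $\Psi(\mathrm U_\beta)$.

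Choose $\xi_0$ inducing the lexicographic order on the exponents of weight $\beta$. Define $S_b$ by $a_{\xi_0}([S_b])=a_{\xi_0}(b)$. For $\xi_0$, the leading exponent of $b$ is its string datum, and the leading coefficient is $1$ [Kas1]. Hence
$$b\equiv[S_b]+\sum_{h_{\xi_0}(b')<h_{\xi_0}(b)}c_{b'}[S_{b'}]\pmod{J_w}.$$

For another generic $\xi$, write $a_\xi(b)=a_\xi([S_{\phi(b)}])$. Then $\phi$ is a permutation of a finite set, and $[S_{\phi(b)}]$ occurs in the displayed expansion. So $\phi$ does not increase $h_{\xi_0}$, which forces $\phi=\mathrm{id}$. Thus $b$ and $[S_b]$ have the same leading exponent and the same leading coefficient for every generic $\xi$. ∎

The operator $T$ only translates the exponents of $\Psi(x)$. So $\mathbf L$ is also adapted, with all leading coefficients $1$. This gives the following.

**Corollary 3.4.** *If $c\in\mathbf L$ occurs in the expansion of $x\in\mathcal A$, then $P(c)\subset P(x)$. For $b_1,b_2\in\mathbf L$ and generic $\xi$, some element of $\mathbf L$ has leading exponent $a_\xi(b_1)+a_\xi(b_2)$. It occurs in $b_1b_2$ with coefficient $q^{\omega(a_\xi(b_1),a_\xi(b_2))}$.*

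**Lemma 3.5.** *If $P(z)\subset P(x)$, then $P(\eta z)\subset P(\eta x)$.*

*Proof.* Fix a generic $\xi$. It suffices to find a generic $\xi'$ with $h_\xi\circ\eta=h_{\xi'}$.

For $m\in\mathbb N^\ell$, the product $y^m=y_1^{m_1}\cdots y_\ell^{m_\ell}$ has a single point as its Newton polytope. By Corollary 3.4, the $y^m$ are scalar multiples of distinct elements of $\mathbf L$, and so are the $\eta(y^m)$. Hence the additive map $m\mapsto h_\xi(\eta y^m)$ is injective. It therefore equals $m\mapsto h_{\xi'}(y^m)$ for a generic $\xi'$.

For any $x\ne0$ and large $m$, the element $y^mx$ is a linear combination of the $y^{m'}$. These have distinct values, so $h_\xi\circ\eta$ and $h_{\xi'}$ agree on $y^mx$. They then agree on $x$. ∎

### 3.4 A convexity lemma

For a lattice polytope $P$ and generic $\xi$, let $a_\xi(P)$ be the vertex at which $\xi$ is maximal.

**Lemma 3.6.** *Let $P,P'\subset\mathbb R^\ell$ be lattice polytopes with $0\in P+P'$. Then $\omega(a_\xi(P),a_\xi(P'))\le0$ for some generic $\xi$.*

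*Proof.* Suppose not. There are finitely many vertices, so these numbers are all at least some $\epsilon>0$.

Let $g,g'$ be the support functions of $P,P'$ on the dual space. They are Lipschitz, and $g+g'\geq0$. Almost everywhere, $\nabla g=a_\xi(P)$ and $\nabla g'=a_\xi(P')$. For $\delta>0$, put $F=\exp(-g-g'-\delta|\xi|)$. Both $F$ and $\nabla F$ decay exponentially.

We claim that
$$\int\omega(\nabla g,\nabla F)\,d\xi=0.$$
For a mollification of $g$, this follows by integration by parts, since $\omega$ is skew and the Hessian is symmetric. The claim then follows by dominated convergence.

The integrand equals
$$-F\cdot\big(\omega(\nabla g,\nabla g')+\delta\,\omega(\nabla g,\nabla|\xi|)\big).$$
The term $\omega(\nabla g,\nabla|\xi|)$ is bounded independently of $\delta$. So for small $\delta$ the integrand is negative almost everywhere, a contradiction. ∎

## 4 The twist and a bilinear form

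Put $\mathbb K=\mathbb Q((q^{1/2}))$ and $\mathfrak m=q^{1/2}\mathbb Q[[q^{1/2}]]$.

### 4.1 Construction of the form

**Proposition 4.1.** *There is a linear map $\tau\colon\mathcal A\to\mathbb K$ such that $\langle x,y\rangle=\tau(\eta(x)y)$ is symmetric and $\langle b,b'\rangle\in\delta_{bb'}+\mathfrak m$ for $b,b'\in\mathbf L$. Moreover, for all $x,y\in\mathcal A$,*
$$\langle \eta(y)x,\eta(y)x\rangle=\langle xy,xy\rangle.\tag{4.1}$$

*Proof.* Put $\lambda=n\rho$ and $D=D_\lambda$. Let $x,y\in\mathcal A$ have weight $\beta$. For $n$ large, both $Dx$ and $Dy$ lie in $A(w)\subset \mathrm U$, and we define
$$\langle x,y\rangle_n=q^{2n(\rho,\beta)+(\beta,\beta)/2}(Dx,Dy).$$
For $z$ of weight zero, put $\tau_n(z)=\langle1,z\rangle_n=(D,Dz)$.

For $x,y\in\mathbf L$, the number $\langle x,y\rangle_n$ is the pairing of the elements of $\mathrm B(w)$ proportional to $Dx$ and $Dy$. So it lies in $\delta_{xy}+q\mathbb Z[[q]]$, and $\langle Tx,Ty\rangle_n=\langle x,y\rangle_{n+1}$. In particular, the $\tau_n$ are uniformly bounded on each finite-dimensional subspace.

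*Step 1: elements of $A(w)$.* Let $\partial_x$ be the adjoint of right multiplication by $x$ on $\mathrm U$. Then $\partial_xD_{v_{w\mu},u}=D_{v_{w\mu},xu}$, so $\partial_x$ preserves $A(w)$. Let $x,y\in A(w)$ have weight $\beta$, and write $r(x)=\sum x_1\otimes x_2$ with homogeneous terms. Since $r$ is multiplicative,
$$(Dx,Dy)=\big(D,\partial_x(Dy)\big)=\sum q^{-(|x_1|,|x_1|)}\big(D,\partial_{x_1}(D)\,\partial_{x_2}(y)\big).$$
Put $\gamma=|x_1|$. By Theorem 2.2(4) and Lemma 2.1, we have in $\mathcal A$
$$\partial_{x_1}(D)=D_{v_{w\lambda},x_1v_\lambda}=q^{-2n(\rho,\gamma)+(\gamma,\gamma)/2}\,D\,\eta(x_1+o(1)).$$
Substitute this and multiply by $q^{2n(\rho,\beta)+(\beta,\beta)/2}$. Each term with $\gamma\ne\beta$ carries the factor $q^{2n(\rho,\beta-\gamma)}$ and tends to zero. The remaining term comes from $x\otimes1$, and gives
$$\langle x,y\rangle_n=\tau_n(\eta(x)y)+o(1).$$

*Step 2: the limit.* Let $x,y\in\mathcal A$ have the same weight. Then $\eta(Tx)\,Ty=\eta(x)y$. Applying Step 1 to $T^mx$ and $T^my$, we obtain, for each fixed large $m$,
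$$\langle x,y\rangle_{n+m}=\tau_n(\eta(x)y)+o(1).$$
Take $x=1$ and use two consecutive values of $m$. This gives $\tau_{n+1}(y)-\tau_n(y)\to0$. The $q$-adic topology is ultrametric, so $\tau_n$ converges to a functional $\tau$. Extend $\tau$ by zero in nonzero weights. Then $\tau(\eta(x)y)=\lim\langle x,y\rangle_n$, which is symmetric and has the required values on $\mathbf L$.

*Step 3: the identity (4.1).* Symmetry says $\tau(\eta(x)z)=\tau(\eta(z)x)$. Taking $x=1$ gives $\tau\circ\eta=\tau$. Hence
$$\tau(\eta^2(y)z)=\tau(\eta(z)\eta(y))=\tau(zy).$$
Taking $z=\eta(x)\eta(y)x$ yields (4.1). ∎

### 4.2 Reality forces a vertex

**Proposition 4.2.** *Let $b\in\mathbf L$, and suppose that $b^n$ is a scalar multiple of an element of $\mathbf L$ for some $n\ge2$. Then $0$ is a vertex of $P(\eta(b)b)$.*

*Proof.* Order $\mathbb K$ so that $q^{1/2}$ is a positive infinitesimal. The form $\langle\,,\rangle$ is then positive definite. Put $m_k=\langle b^k,b^k\rangle$. Since $b^n$ has leading coefficient $1$, it lies in $\mathbf L$. So $m_0,m_1,m_n\in1+\mathfrak m$.

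We have $m_k=\langle b^{k-1},\eta(b)b^k\rangle$. By (4.1) and the Cauchy–Schwarz inequality, $m_k^2\le m_{k-1}m_{k+1}$. Thus the ratios $m_{k+1}/m_k$ are non-decreasing, so
$$m_1/m_0\le m_2/m_1,\qquad (m_2/m_1)^{n-1}\le m_n/m_1 .$$
Hence $m_2\in1+\mathfrak m$.

Write $\eta(b)b=\sum_{c\in\mathbf L}\gamma_cc$, with $\gamma_c\in\mathbb Z[q^{\pm1/2}]$. By (4.1), this element has squared norm $m_2$. Almost orthonormality shows that all $\gamma_c$ lie in $\mathbb Z[q^{1/2}]$, and that exactly one has a nonzero constant term. Since $\langle1,\eta(b)b\rangle=m_1\in 1+\mathfrak m$, that one is $\gamma_1$.

In particular, $1$ occurs in $\eta(b)b$. So $0\in P(\eta b)+P(b)$, by Corollary 3.4. Lemma 3.6 provides a generic $\xi$ with $\omega(a_\xi(\eta b),a_\xi(b))\le0$. By Corollary 3.4, the element $c\in\mathbf L$ with leading exponent $a_\xi(\eta b)+a_\xi(b)$ has $\gamma_c=q^j$ with $j\le0$. Therefore $c=1$, and $a_\xi(\eta(b)b)=0$. ∎

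## 5 Main results

### 5.1 An intrinsic characterization of real elements

For $b\in\mathrm B(w)$ and $\lambda=n\rho$ with $n$ large, put $b^\vee=D_{v_{w\lambda},u_b}$. It is proportional to $D_\lambda\eta(b)$, so it is nonzero and lies in $\mathrm B(w)$.

**Lemma 5.1.** *Let $b\in \mathrm B(w)$.*

1. *The modules $L_{D_\mu}\circ L_b$ and $L_b\circ L_{D_\mu}$ are simple for every dominant $\mu$.*
2. *For $n$ large, there is a surjection $L_{b^\vee}\circ L_b\to L_{D_\lambda}$.*

*Proof.* Let $\tilde w$ be obtained from $w$ by replacing each $s_i$ with $\prod_{j\in i}\tilde s_j$. Let $\tilde D_\mu$ be the minor for $\tilde w$ and the weight with coordinates $\mu(h_i)$ at all $j\in i$.

We first identify $L_{D_\mu}$. The element $D_\mu$ is the only member of $\mathrm B^{\rm up}$ of weight $\mu-w\mu$ orthogonal to all $\mathrm Uf_i^{\mu(h_i)+1}$. The same description applies to $\tilde D_\mu$. So $\tilde D_\mu$ is $\sigma$-fixed, and equals $[L_c]$ for some $c$. By Theorem 2.4(2), $c$ inherits the orthogonality. Hence $[L_{D_\mu}]=\tilde D_\mu$.

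For both Cartan data, the definition of the minors gives
$$r(D_\mu)=\sum_cD_{v_{w\mu},\,c^{\rm low}v_\mu}\otimes c.\tag{5.1}$$

(1) By Theorem 2.2(1) and (5.1), some term $b\otimes c$ occurs in $r(D_{\mu'})$ for some $\mu'$. So a shift of $L_b\boxtimes L_c$ is a composition factor of $\operatorname{Res}L_{D_{\mu'}}$. Formula (5.1) for the symmetric datum then shows $[L_b]\in\tilde{\mathrm B}(\tilde w)$. Now apply Theorem 2.2(2) to the symmetric datum.

(2) Put $\beta=|b|$ and $d=d_n(\beta)$. The number $d$ is the same for both data. For $|c|=\beta$ and $n$ large, Lemma 2.1 and almost orthonormality give
$$c^{\rm low}v_\lambda\in q^{-d}\Big(u_c+\sum_{c'}q\,\mathbb Q[[q]]\,u_{c'}\Big).$$
Insert this in (5.1) and use Theorem 2.2(1).

For the symmetric datum, it follows that the restriction of $L_{D_\lambda}$ with second weight $\beta$ has no composition factor of degree below $-d$. For $\mathfrak g$, it follows that $q^{-d}b^\vee\otimes b$ has coefficient $1$ in $r(D_\lambda)$. So $q^{-d}L_{b^\vee}\boxtimes L_b$ is a composition factor of that restriction.

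The restriction is self-dual. Hence $q^dL_{b^\vee}\boxtimes L_b$ is a composition factor of the largest degree. By (P), it is a submodule. Frobenius reciprocity gives the surjection. ∎

For generic $\xi$ and $0\neq x\in\mathcal A$, put
$$\epsilon_\xi(x)=h_\xi(\eta x)+h_\xi(x).$$
This function is additive on products and invariant under $T$. The origin is a vertex of $P(\eta(x)x)$ if and only if $\epsilon_\xi(x)=0$ for some generic $\xi$. We claim that
$$\epsilon_\xi(x)\ge0,\ \text{ and equality forces $x$ to be a scalar multiple of an element of }\mathbf L.\tag{5.2}$$

For $x\in\mathbf L$, the inequality follows from Lemma 5.1(2) and Theorem 3.3(3), which give $h_\xi(b^\vee)+h_\xi(b)\ge h_\xi(D_\lambda)$. In general, let $c\in\mathbf L$ occur in $x$. Then $\eta(c)$ occurs in $\eta(x)$, so $h_\xi(x)\geq h_\xi(c)$ and $h_\xi(\eta x)\ge h_\xi(\eta c)$. Thus $\epsilon_\xi(x)\ge\epsilon_\xi(c)\geq0$. If $\epsilon_\xi(x)=0$, then $h_\xi(c)=h_\xi(x)$ for every such $c$. Since $\mathbf L$ is adapted, only one $c$ occurs.

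**Theorem 5.2.** *Conditions (1)–(5) of Theorem 1.2 are equivalent.*

*Proof.* The implications (1)⇒(2) and (4)⇒(5) are clear. The implication (2)⇒(3) is Proposition 4.2.

(3)⇒(4). Choose $\xi$ with $\epsilon_\xi(x)=0$, so that $\epsilon_\xi(x^n)=0$. Let $z\neq0$ satisfy $P(z)\subset nP(x)=P(x^n)$. By Lemma 3.5,
$$h_\xi(z)\le h_\xi(x^n),\qquad h_\xi(\eta z)\le h_\xi(\eta x^n).$$
By (5.2), both are equalities, and both $z$ and $x^n$ are multiples of elements of $\mathbf L$. These elements have the same leading exponent, so they coincide.

(5)⇒(1). Let $b\in\mathbf L$ occur in $x$. By Corollary 3.4, the element $b^2$ and every basis element occurring in it have Newton polytope inside $2P(x)$. So all of them are multiples of $x^2$. Hence $b$ is real and $h_\xi(b)=h_\xi(x)$ for generic $\xi$. Only one such $b$ can occur. ∎

**Theorem 5.3.** *Theorem 1.3 holds.*

*Proof.* Let $b\in\mathrm B^{\rm up}$ be real, and fix $n\geq2$. Choose $w$ so that $J_w$ vanishes in all weights of height at most $2n\operatorname{ht}|b|$. In these weights, $\mathrm U$ embeds in $\mathcal A$ compatibly with the bases.

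(1) By Theorem 3.3, the elements $[S_b]$ and $b$ have the same Newton polytope and the same leading coefficients. Condition (4) of Theorem 1.2 gives $[S_b]=b$.

The element $b^n$ satisfies condition (3). So it equals a real basis element up to a power of $q$. By what we just proved, $[S_b^{\circ n}]=b^n$ is the class of a simple module. Thus $S_b^{\circ n}$ is simple.

(2) The elements $x,y$ are homogeneous. Choose $\xi$ with $\epsilon_\xi(b)=0$. Then $\epsilon_\xi(x)+\epsilon_\xi(y)=0$, so both terms vanish by (5.2). Apply Theorem 5.2. ∎

### 5.2 Leclerc's conjecture

**Proposition 5.4.** *Let $b,c\in\mathbf L$, and suppose $\epsilon_\xi(b)=0$. Each of the products $bc$ and $c\,\eta(b)$ has the form*
$$q^sb''+\sum_{c'\neq b''}\gamma_{c'}c',\qquad\gamma_{c'}\in q^{s-1}\mathbb Z[q^{-1}].$$
*Here $s\in\frac12\mathbb Z$, and $b''\in\mathbf L$ has the same $\xi$-leading exponent as the product.*

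*Proof.* Applying $T$ and undoing the rescaling, we may assume $b,c\in\mathrm B(w)$. We may also replace $\eta(b)$ by $b^\vee$. The hypothesis becomes
$$h_\xi(b^\vee)+h_\xi(b)=h_\xi(D_\lambda).$$

Let $X\subset L_b\circ L_c$ be a simple submodule. By Lemmas 2.3 and 5.1(2), there is a nonzero map $L_{b^\vee}\circ X\to L_{D_\lambda}\circ L_c$. Its target is simple by Lemma 5.1(1), so it is surjective. Therefore
$$h_\xi(X)\ge h_\xi(D_\lambda)+h_\xi(c)-h_\xi(b^\vee)=h_\xi(b)+h_\xi(c).$$
By Lemma 3.2(3), the socle of $L_b\circ L_c$ is simple. It is the unique composition factor with the maximal value of $h_\xi$.

By Corollary 3.4, the element $b''$ occurs in $bc$ with a coefficient $q^s$. Theorems 2.4(1) and 3.3(3) then identify the socle with $q^sL_{b''}$. By (P), all other composition factors have degree less than $s$. A second application of Theorem 2.4(1) gives the stated form.

For $cb^\vee$, let $X\subset L_c\circ L_{b^\vee}$ be simple. The reversed form of Lemma 2.3 gives a surjection $X\circ L_b\to L_c\circ L_{D_\lambda}$. The rest of the argument is the same. ∎

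**Theorem 5.5.** *Let $b\in\mathbf L$ be real and $c\in\mathbf L$. Then either $bc\in q^{\mathbb Z/2}\mathbf L$, or*
$$bc=q^hb'+q^sb''+\sum_{c'\neq b',b''}\gamma_{c'}c'$$
*with $b'\ne b''$, $h<s$, and $\gamma_{c'}\in q^{h+1}\mathbb Z[q]\cap q^{s-1}\mathbb Z[q^{-1}]$. Consequently, Theorem 1.4 holds.*

*Proof.* By Theorem 5.2, we can apply Proposition 5.4 to $bc$. This gives the term $q^sb''$ and the upper bound on the other coefficients.

The element $\eta^{-1}(b)$ is also real. So Proposition 5.4 applies to $cb=c\,\eta(\eta^{-1}b)$. Reversing this product inverts $q$, which gives the term $q^hb'$ and the lower bound.

If $b'=b''$, then $h=s$, and the two bounds leave no room for further terms. Otherwise $h<s$, and the expansion is as stated. Since $\mathbf L$ is the common triangular basis, this proves Qin's analog [Q1, Conjecture 5.3] for $\mathcal A$.

For Conjecture 1.1, choose $w$ so that $J_w$ vanishes in the weights $|b_1|$, $|b_2|$, $2|b_1|$ and $|b_1|+|b_2|$. Apply the result to the rescaled images of $b_1$ and $b_2$. Undoing the rescaling multiplies all coefficients by the same power of $q^{1/2}$. ∎

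**Remark 5.6.** For a cluster monomial $b$, the terms $b''$ and $b'$ are determined by a degree and a codegree in a seed containing $b$ [Q1, Lemma 5.1]. For an arbitrary real $b$, Proposition 5.4 determines them by leading exponents for two linear forms that depend only on $b$. In particular, $c\mapsto b'$ and $c\mapsto b''$ are injective.
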